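\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Eb}{\overline{\mathbb E}}
\newcommand{\A}{\mathbb A}
\newcommand{\ep}{\varepsilon}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\sT}{\mathsf T}
\newcommand{\se}{\mathsf e}
\newcommand{\ol}{\overline}
\newcommand{\dist}{\operatorname{dist}}

\title{A scaling limit for Liouville quantum gravity geodesics\\ as the central charge tends to 25}
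\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Liouville first passage percolation with parameter $\xi>0$ converges to the Liouville quantum gravity (LQG) metric with matter central charge $25-6Q(\xi)^2$. We identify an explicit scaling limit for its geodesics as $\xi\to\infty$, that is, as the central charge tends to 25.

Consider a geodesic ending at a point sampled from harmonic measure on the boundary of a metric ball. Let $\cL(r)$ be the length which remains when it first comes within Euclidean distance $r$ of its endpoint. We prove that, seen from a typical small scale $r$, the process $t\mapsto\log(\cL(r)/\cL(re^{-\xi t}))$ converges to the subordinator with L\'evy measure $\frac2\pi\frac{dx}{e^x-1}$. This is the tagged fragment of Aldous's critical beta-splitting tree. Its mean determines the distance exponent: $Q(\xi)\sim\pi/(3\xi^2)$.
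\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Liouville first passage percolation}

Let $h$ be a whole-plane Gaussian free field (GFF), with covariance $\log(1/|z-w|)+O(1)$. Write $h_r(z)$ for its circle averages and normalize by $h_1(0)=0$. For $\xi>0$, \emph{Liouville first passage percolation} (LFPP) is the metric obtained by integrating $e^{\xi h^*_\ep}$ along paths, where $h^*_\ep$ is a mollification of $h$ at scale $\ep$. The median $\mathfrak a_\ep$ of the distance across the unit square satisfies
\[
\mathfrak a_\ep=\ep^{1-\xi Q+o_\ep(1)}
\]
for an exponent $Q=Q(\xi)>0$~\cite{DG-tight}. Ding and Gwynne~\cite{DG-compare} showed that the error is at most polylogarithmic. After division by $\mathfrak a_\ep$, LFPP converges to the \emph{LQG metric} $D_h$ with matter central charge $\mathbf c_{\mathrm M}=25-6Q^2$. This was proved in~\cite{DDDF,GM-unique} when $Q>2$ and in~\cite{DG-tight,Pfeffer,DG-unique} for all $\xi$.

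These constructions are not explicit, and exact computations have centered on $\xi=1/\sqrt6$, where the metric is that of the Brownian map. For large $\xi$, it is shown in~\cite{GP} that $Q(\xi)\to0$, so that $\mathbf c_{\mathrm M}\to25$, and in~\cite{DGS} that $Q(\xi)\geq c\xi^{-1}e^{-C\xi}$. Problem~1.10 of~\cite{DG-unique} asks what happens to the metric, its balls and its geodesics in this limit.

When $\xi$ is large, the length of a path comes from a few bottlenecks where the field is highest. The quantity $\xi^{-1}\log D_h$ sees only the highest one. We study $D_h$ itself, which also sees \emph{ties}: bottlenecks whose heights differ by $O(1/\xi)$, and which therefore carry comparable lengths. Ties occur about once every $\xi$ logarithmic scales, and we determine their limiting law.

\subsection{The LQG metric}

We use the following properties, valid for all $\xi>0$~\cite{Pfeffer,DG-unique}.
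\begin{enumerate}[I.]
\item $D_h$ is a lower semicontinuous length metric, which may take the value $\infty$. Points at finite distance are joined by geodesics. The identity map from $(\mathbb C,D_h)$ to the Euclidean plane is locally H\"older continuous and sends bounded sets to bounded sets.
\item The lengths of paths in an open set $U$ are determined by $h|_U$. In particular, metric balls are local sets in the sense of~\cite{SS}; see~\cite{DG-confluence}.
\item For continuous $f$, the length element of $D_{h+f}$ is $e^{\xi f}$ times that of $D_h$.
\item $D_h(rz+a,rw+a)=D_{h(r\cdot+a)+Q\log r}(z,w)$ for $r>0$ and $a\in\mathbb C$.
\item For fixed $\xi$, the probability that the distance around the annulus $\A_{r,2r}(z)$ exceeds $Ar^{\xi Q}e^{\xi h_r(z)}$ decays faster than any power of $A$.
\end{enumerate}

\subsection{Main results}

Let $B_r=B_r(0)$ be the Euclidean ball. Let $p\in(0,1/4)$ be a small universal constant, chosen in the proof of Lemma~\ref{lem-total}, and let $s=s(\xi)$ be the $p$-quantile of $D_h(\partial B_1,\partial B_2)$. Consider the metric ball
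\[
K=K(h):=\{z:D_h(\ol B_1,z)\leq s\}.
\]
Let $W$ be an independent Brownian motion started from $10$, let $T$ be its hitting time of $K$, and put $x=W_T$. We work on the event
\[
\mathcal E:=\{K\subset B_6,\ |x|\geq3/2\}
\]
that the ball is macroscopic and $x$ is away from the source. Let $P$ be a geodesic from $\ol B_1$ to $x$, and let $\cL(r)$ be the length of the part of $P$ after its first entrance into $B_r(x)$. For $v,t\geq0$, define
\[
X^v_t:=\log\frac{\cL(e^{-v})}{\cL(e^{-v-\xi t})}.
\]
Finally, let $X$ be the driftless subordinator with L\'evy measure
\[
\Pi(dy)=\frac2\pi\,\frac{dy}{e^y-1},\qquad y>0 .
\]

\begin{thm}\label{thm-main}
We have $\inf_\xi\PP[\mathcal E]>0$. For all $t_1,\dots,t_k\geq0$ and each bounded continuous $F:\mathbb R^k\to\mathbb R$,
\[
\frac1{\xi^3}\int_0^{\xi^3}F(X^v_{t_1},\dots,X^v_{t_k})\,dv\longrightarrow\E[F(X_{t_1},\dots,X_{t_k})]\qquad\text{as }\xi\to\infty,
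\]
in probability under $\PP[\,\cdot\mid\mathcal E]$.
\end{thm}

The statement is quenched: a single geodesic displays the whole law of $X$ as the scale varies. Up to the time change $2/\pi$, the process $e^{-X}$ is the size of a tagged fragment in the critical beta-splitting tree~\cite{Aldous,AP}. Sampling points from the geodesic gives the discrete form of this connection.

\begin{cor}\label{cor-descent}
Condition on $\mathcal E$ and let $V$ be uniform on $[0,\xi^3]$. Sample $k$ independent points according to length from the part of $P$ after it enters $B_{e^{-V}}(x)$. Let $N_t$ be the number of them which $P$ visits after it enters $B_{e^{-V-\xi t}}(x)$. As $\xi\to\infty$, the finite-dimensional distributions of $N$ converge to those of the Markov chain which jumps from $j$ to $j-i$ at rate $2/(\pi i)$ for $1\leq i\leq j$.
\end{cor}

Indeed, $\binom ji\int_0^1(1-y)^iy^{j-i}\frac{dy}{1-y}=1/i$. The limit is the harmonic descent chain of~\cite{AJL}. The proof of Theorem~\ref{thm-main} also matches the distance exponent with the mean $\E X_1=\frac2\pi\cdot\frac{\pi^2}6$.

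\begin{thm}\label{thm-Q}
As $\xi\to\infty$, we have $\xi^2Q(\xi)\to\pi/3$.
\end{thm}

\begin{remark}
Theorem~\ref{thm-main} concerns the endpoint of a geodesic and an average over the first $\xi^3$ scales. We expect that the length measure of a whole geodesic converges to the full critical beta-splitting tree, run at speed $4/\pi$. We do not prove this.
\end{remark}

The proof draws on several earlier ideas. The metric graph GFF is due to Lupu~\cite{Lupu}, its flux martingales to Lupu and Werner~\cite{LW}, and our explorations are pieces of the first passage sets of Aru, Lupu and Sep\'ulveda~\cite{ALS}. The exponential martingales in Lemmas~\ref{lem-mart} and~\ref{lem-screen} are versions of the vertex observables of SLE$_4$; see~\cite{KM}. Lemma~\ref{lem-entropy} combines Zygmund's $L\log L$ argument~\cite{Zygmund} with the mean value property behind Makarov's theorem~\cite{Makarov}. Our use of good scales, in which an unknown normalization cancels, follows~\cite{DG-compare}. The constant $\pi^2/6$ arises from ties in a similar way in hierarchical min-plus models~\cite{AC,CDDS}.

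\section{Preliminaries}

\subsection{Notational conventions}

Throughout, $\beta:=1/\xi$. Constants $c,C>0$ may change from line to line and, unless stated otherwise, do not depend on $\xi$. We write $\A_{r,r'}(z)=B_{r'}(z)\setminus\ol{B_r(z)}$, and $(\cdot,\cdot)_\nabla$ for the Cameron--Martin inner product. For a square $S$, we write $aS$ for the concentric square with $a$ times the side length. The \emph{Beurling estimate} says that Brownian motion started within distance $r$ of a connected set of diameter at least $R$ travels distance $R$ before hitting it with probability at most $C(r/R)^{1/2}$.

\subsection{Estimates for the GFF across scales}

\begin{lem}[{\cite[Lemma 3.1]{GM-local}}]\label{lem-iterate}
For each $A>0$ there is $p>0$ with the following property. Let $r_{j+1}=e^{-3}r_j$, and let $E_j$ be events of probability at least $1-p$ determined by $h|_{\A_{r_j/2,4r_j}(z)}$ modulo additive constant. Then at least $90\%$ of $E_1,\dots,E_k$ occur, except with probability $Ce^{-Ak}$.
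\end{lem}

Let $\|h\|_{z,r}$ be the norm of $h(z+r\cdot)-h_r(z)$ in $H^{-1}(B_{100})$.

\begin{lem}\label{lem-norm}
The maximum of $\sum_{j=0}^{2n}\|h\|_{z,e^{-j}}^2$ over $z\in e^{-2n}\mathbb Z^2\cap B_7$ has mean at most $Cn$, and exceeds $Cn$ with probability at most $e^{-n}$.
\end{lem}

\begin{proof}
Each term has the same finite mean. The Poincar\'e inequality on the annuli $\A_{e^{-j-1},e^{-j}}(z)$ gives $\sum_j\|g\|^2_{z,e^{-j}}\leq C(g,g)_\nabla$. So the square root of the sum is Lipschitz in the Cameron--Martin norm. Apply Gaussian concentration and a union bound.
\end{proof}

\subsection{Conjugate functions and harmonic measure}

For a local set, we write $\fh$ for the conditional mean of the field on its complement and $G$ for the Green's function of the complement. If the set is connected, each complementary component is simply connected in the Riemann sphere.

\begin{lem}\label{lem-mart}
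Let $K_t\supset\ol B_1$ be an increasing, Hausdorff-continuous family of connected local sets. Let $\mathsf M_t$ be the increment from $z_0$ to $z$ of a harmonic conjugate of $\fh_t$. Then $G_t(z_0,z)e^{\pm\mathsf M_t}$, set to zero once $G_t(z_0,z)=0$, is a supermartingale.
\end{lem}

\begin{proof}
The values of $\fh_t$ are continuous local martingales with covariations $-dG_t$. Map the component of $z_0$ to the disc, sending $z_0$ to $0$ and $z$ to $a\in(0,1)$. Let $\nu_t$ be the Loewner driving measure and $u=e^{i\theta}$. Hadamard's formula gives
\[
-\frac{d}{dt}\log G_t=\int\frac{1-a^2}{\log(1/a)}\,\frac{\nu_t(du)}{|u-a|^2},\qquad
\frac12\frac d{dt}\langle\mathsf M\rangle_t=\int\frac{2a^2\sin^2\theta}{|u-a|^2}\,\frac{\nu_t(du)}{|u-a|^2}.
\]
We have $(1-a^2)/\log(1/a)\geq2a$ and $|\sin\theta|\leq|u-a|$. Hence $G_te^{\langle\mathsf M\rangle_t/2}$ is non-increasing, and $G_te^{\pm\mathsf M_t}$ is its product with a positive local martingale.
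\end{proof}

Let $\{f_i\}$ be a smooth, translation-invariant partition of unity subordinate to the balls of radius $r$ centered on $r\mathbb Z^2$.

\begin{lem}\label{lem-entropy}
Let $K$ be compact and connected with $\ol B_1\subset K\subset B_6$. Let $\dist(z_0,K)=R_0$, where $10r<R_0<R_1<1$ and $(R_0/R_1)^{1/2}\log(R_1/r)\leq1$. Let $u_i$ be the harmonic extension of $f_i|_K$, and $\Psi_i$ its conjugate with $\Psi_i(z_0)=0$. Start $W$ from $z_0$, and let $\se$ be its last time before $T$ in $\{\dist(\cdot,K)\geq r\}\cap\ol{B_{R_1}(z_0)}$. Summing over the $f_i$ whose support meets $B_{R_1}(z_0)$,
\[
\sum_i\E|\Psi_i(W_\se)|\geq\frac2\pi\log\frac{R_0}r-C.
\]
\end{lem}

\begin{proof}
For $w=u+iv$ with $u\geq0$, the harmonic function $-\frac2\pi\operatorname{Re}(w\log w)$ is at most $|v|-\frac2\pi u\log u$. Optional stopping gives
\[
\E|\Psi_i(W_T)|\geq\tfrac2\pi\big(\E[(f_i\log f_i)(W_T)]-u_i(z_0)\log u_i(z_0)\big).
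\]
The first terms sum to at least $-C$. The sum of $-u_i(z_0)\log u_i(z_0)$ over all $i$ is the entropy of an index chosen with probabilities $f_i(W_T)$. By the Beurling estimate, the omitted indices contribute at most $C$ to it.

To bound this entropy, let $K^+$ be the union of the closed squares of $r\mathbb Z^2$ meeting $K$. Let $\phi$ map the disc onto the component of $z_0$ in its complement, with $\phi(0)=z_0$. The differential entropy of harmonic measure on $\partial K^+$ with respect to arclength is the boundary average of $\log(2\pi|\phi'|)$. This is at least $\log R_0-C$, by Jensen's formula and Koebe's theorem. Each square has perimeter $4r$, so the first square hit has entropy at least $\log(R_0/r)-C$. The displacement from that square to $W_T$, in units of $r$, has bounded entropy by Beurling. This proves the inequality with $T$ in place of $\se$.

Let $\sigma\leq\se$ be the first time that $W$ is within distance $r$ of $K$ or leaves $B_{R_1}(z_0)$. The martingales $u_i(W)$ and $\Psi_i(W)$ have the same quadratic variation, and $0\leq u_i\leq1$. The inequalities of Davis and Doob give
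\[
\E\sup_{\sigma\leq t\leq T}|\Psi_i(W_t)-\Psi_i(W_\sigma)|\leq C\,\E\big[u_i(W_\sigma)\log(e/u_i(W_\sigma))\big].
\]
The sum over $i$ inside the last expectation is at most $C$ if $W_\sigma$ is within distance $r$ of $K$. Otherwise it is at most $C\log(R_1/r)$, and this case has probability at most $C(R_0/R_1)^{1/2}$.
\end{proof}

\section{Proof of the scaling limit}\label{sec-limit}

In this section we prove Theorems~\ref{thm-main} and~\ref{thm-Q}, using the following bound, which is proved independently in Section~\ref{sec-upper}.

\begin{prop}\label{prop-upper}
$\limsup_{\xi\to\infty}\xi^2Q(\xi)\leq\pi/3$.
\end{prop}

\subsection{Outline of the proof}

In Section~\ref{sec-total} we show that $\log\cL$ decreases by at most $\xi Q$ per scale on average, and that $\fh$ is nearly constant around $x$ at most scales. If the field is lowered by $\ep$ near $x$, the ball must grow so as to make $\fh$ nearly constant again. Lemmas~\ref{lem-mart} and~\ref{lem-entropy} show that this growth intercepts $W$ with probability at least about $2\ep/\pi$ per scale (Section~\ref{sec-shift}). The Cameron--Martin theorem transfers this to shifts of order $\beta$, which detect ties (Section~\ref{sec-ties}). Thus the jumps of $-\log\cL$ have conditional intensity at least $\Pi$. By Proposition~\ref{prop-upper}, these jumps already account for the whole decrease. So the intensity is exactly $\Pi$ and nothing else contributes (Section~\ref{sec-conclude}).

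We first check that $\PP[\mathcal E]\geq c$. The ball reaches $\partial B_2$ with probability at least $p$. By IV, the distance across $\A_{3,6}(0)$ exceeds $s$ with probability at least $1/2-p$. The joint law of the field near these two annuli is equivalent to the product of its marginals and does not depend on $\xi$. So both events occur with probability at least $c$, and then $\mathcal E$ has conditional probability at least $c$.

Put $n=\xi^3$ and fix small $a,\zeta>0$. Let $\varkappa$ be the hitting time by $W$ of $B_\rho$, where $\rho$ is independent and uniform on $[1+a,1+2a]$, and put
\[
\cA:=\{K\subset B_6,\ T<\varkappa\}.
\]
Since $\PP[\mathcal E\setminus\cA]\leq Ca$, it suffices to prove convergence in probability on $\cA$. Let $\sigma_j$ be the first time that $\dist(W,K)=e^{-j}$, and $\varsigma=\sigma_{8\log n}$. By Beurling and the randomness of $\rho$,
\begin{equation}\label{eqn-alive}
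\PP[\varsigma\leq\varkappa\leq T+e^{-\zeta n}]=O(n^{-2}).
\end{equation}
All events below carry the restriction that $\varkappa$ has not yet occurred. By~\eqref{eqn-alive} it does not matter at which of the relevant times this is imposed, and we suppress it.

\subsection{Total decrease and flatness}\label{sec-total}

Fix a large $M$ with $e^M\in\mathbb N$. The \emph{levels} are the integers $k\in[\zeta n/M,n/M]$, and $R_k:=e^{-kM}$. We write $\Eb$ for expectation averaged over the levels. For $\mathcal R>1$, call $k$ \emph{rough} if $K\subset B_6$ and there is $t<T$ such that $\dist(W_t,K)\in[R_k/\mathcal R,R_k]$ and $\fh$ oscillates by more than $1/\mathcal R$ on the hyperbolic ball of radius $\mathcal R$ about $W_t$.

\begin{lem}\label{lem-total}
Let $r_*=e^{-(1+\zeta/2)n}$. As $\xi\to\infty$ with the other parameters fixed,
\begin{equation}\label{eqn-total}
\E\big[\min\{\log(s/\cL(r_*)),n^2\};\cA\big]\leq(1+2\zeta)\,\xi Qn\,\PP[\cA]+o(\beta n),
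\end{equation}
and the expected proportion of rough levels tends to zero.
\end{lem}

\begin{proof}
\emph{Step 1: good scales.} Let $j$ range over $3\mathbb Z\cap[(1+\zeta)n,(1+2\zeta)n]$ and put $\varrho_j=n^8e^{-j}$. Call $z\in e^{-2n}\mathbb Z^2$ \emph{good} if
\begin{equation}\label{eqn-good}
D_h(\text{across }\A_{\varrho_j,2\varrho_j}(z))\geq s\,\varrho_j^{\xi Q}e^{\xi h_{\varrho_j}(z)}
\end{equation}
for at least $90\%$ of these $j$. Each of these events has probability at least $1-p$ by IV. By Lemma~\ref{lem-iterate} we can choose a universal $p$ so that a given ball of radius $n^9e^{-(1+\zeta)n}$ contains a bad point with probability at most $e^{-100\zeta n}$.

Let $k=\lceil1/\zeta\rceil$. For $k$ balls separated by a large multiple of their radius, the joint law of the fields in them, each modulo additive constant, has density bounded in $L^2$ with respect to the product law. So all $k$ contain bad points with probability at most $Ce^{-50k\zeta n}$. By a union bound, except with probability $e^{-cn}$, the bad points in each ball of radius $e^{-n}$ in $B_7$ are covered by $k$ balls of radius $Cn^9e^{-(1+\zeta)n}$. By Beurling, after time $\sigma_{(1+\zeta/2)n}$ the path $W$ avoids these balls until time $T$, except with probability $e^{-cn}$. Hence the grid point $z$ nearest to $x$ is good.

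\emph{Step 2: comparison with $\fh$.} The following also hold, except with probability $O(n^{-3})$.
\begin{itemize}
\item $|W_{\sigma_j}-x|\leq\varrho_j/10$ for all $j$, and $|W_{\sigma_j}-x|\leq Ce^{-j}$ for $90\%$ of them. Indeed, the variables $e^i|W_{\sigma_{i+1}}-W_{\sigma_i}|$ are dominated by independent variables with tail $Cy^{-1/2}$.
\item $\sum_{j-9\log n\leq i\leq j}\|h\|_{z,e^{-i}}\leq C\log n$ for $90\%$ of the $j$, by Lemma~\ref{lem-norm}.
\item For all $j$, $\fh(W_{\sigma_j})$ is within $C\log n$ of a smooth radial average of $h$ over $B_{e^{-j}/2}(W_{\sigma_j})$. Indeed, given $K$ and $W$ the difference is Gaussian with bounded variance.
\end{itemize}
Let $\Delta_j$ be the distance across $\A_{\varrho_j/2,3\varrho_j}(W_{\sigma_j})$. Since $P$ crosses this annulus, $\Delta_j\leq\cL(r_*)\leq s$. Any $j$ satisfying~\eqref{eqn-good} and the conditions above has
\begin{equation}\label{eqn-stop}
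\fh(W_{\sigma_j})\leq H+\beta\log(\Delta_j/s),\qquad H:=(1+2\zeta)Qn+C\log n .
\end{equation}

\emph{Step 3: optional stopping.} Given $h$, the process $\fh(W_t)$ is a martingale. Run it from $\varsigma$ to the first $\sigma_j$ satisfying~\eqref{eqn-stop}, or to the last $\sigma_j$ if there is none. By the Gaussian comparison in Step 2 and the usual bound for the maximum of averages of $h$, on $\{K\subset B_6\}$ its initial and final values have $L^2$ norms $O(\log n)$ and $O(n)$. Taking expectations in~\eqref{eqn-stop} gives~\eqref{eqn-total}, since $\xi\log n=o(\beta n)$.

The same inequality shows that the stopped martingale has $L^1$ norm at most $2H+C\log n$. By Proposition~\ref{prop-upper}, this is $O(\xi)=o(\sqrt n)$. By Burkholder's weak-type inequality, its quadratic variation is $o(n)$ in probability. On the other hand, stop at the first time witnessing that $k$ is rough. By the maximum principle and the Beurling projection theorem, with conditional probability at least $c$ the quadratic variation grows by $c$ before $W$ moves hyperbolic distance $\mathcal R+1$. These time intervals have bounded overlap as $k$ varies. So the number of rough levels is $o(n)$ in probability.
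\end{proof}

\subsection{The effect of a small shift}\label{sec-shift}

Let $\sT(h)$ be the hitting time of $K(h)$ if $K(h)\subset B_6$, and $0$ otherwise. It is non-decreasing in $h$. At level $k$ put
\[
R=R_k,\qquad R_0=e^{-\zeta M}R,\qquad r=e^{-(1-2\zeta)M}R,\qquad\delta=\delta_k=e^{-(1-\zeta)M}R .
\]
Divide the plane into squares $S$ of side $R$, using an independent uniform shift. Divide time into \emph{blocks} of length $\delta_k^2$. These are nested as $k$ varies and have a common independent uniform shift. Let $t_k$ be the end of the block containing $T$, and $S_k$ the square containing $W_{t_k}$.

Let $0\leq f_S\leq1$ be a fixed smooth bump, rescaled to equal $1$ on $7S$ and be supported in $9S$. Let $f_1,\dots,f_J$ be the members of the partition of unity at scale $r$ which are supported in $7S$. Let $\Xi_S$ be the largest of $|(h,f_S)_\nabla|$ and the $|(h,f_i)_\nabla|$. By Lemma~\ref{lem-norm}, summing over the squares within distance $20R$ of $x$,
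\begin{equation}\label{eqn-score}
\Eb\Big[\sum_S(h,f_S)_\nabla^2;\cA\Big]\leq CM,\qquad\Eb\Big[\sum_S\Xi_S^2;\cA\Big]\leq C_M .
\end{equation}
Let $\mathcal C_S=\{\Xi_S\leq\ep^{-3/4}\}$. On this event, shifting $h$ by $O(\ep)$ times these functions changes the density of its law by a factor $1+o_\ep(1)$.

Call a weight $\chi_S\in[0,1]$ \emph{admissible} if it is determined by the grids and by the paths from $\ol B_1$ of length at most $s$ which avoid $9S$, parametrized by length. It is unchanged by shifts supported in $9S$, and is known once the shifted ball has been explored. Let $E_S$ be the event
\[
\mathcal C_S\cap\{\sT(h)>0,\ W[T,t_k]\subset S,\ \sT(h+\ep f_S)>t_k\}.
\]

\begin{lem}\label{lem-shift}
Fix $\zeta$. Take $M$ large, then $\ep$ small, then $\xi$ large. For all admissible weights,
\[
\Eb\sum_S\chi_S1_{E_S}\geq\ep M\Big(\frac2\pi\Eb[\chi_{S_k};\cA]-C\zeta\Big),
\]
with $C$ universal.
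\end{lem}

\begin{proof}
Put $h^i=h+\ep(f_S-f_1-\dots-f_i)$, so that $h^0\geq\dots\geq h^J\geq h$. Let $F_i$ be the event that $K$ meets $9S$ and that $W[t,t+\delta^2]\subset S^-:=(1-\zeta)S$ for some $t\in[\sT(h^i),\sT(h^0)-\delta^2)$. These events increase with $i$, and $F_0=\emptyset$. Let
\[
\mathsf p:=\Eb\sum_S\chi_S1_{F_J\cap\mathcal C_S}.
\]

\emph{Step 1: interceptions outside $S$.} Let $\tau_1,\tau_2,\dots$ be the successive entrance times of $W$ into $S^-$ after visits to $S^c$. On $F_J\cap\mathcal C_S$, either $E_S$ occurs or $\sT(h)\leq\tau_l<\sT(h^0)$ for some $l$. The indicator of the second case is at most $w_S(h^0)-w_S(h)\geq0$, where
\[
w_S(h):=1\{K\cap9S\neq\emptyset\}\,\#\{l:\tau_l<\sT(h)\}.
\]
Apply Cameron--Martin with a Lipschitz cutoff of $(h,f_S)_\nabla$ at $\ep^{-3/4}$. This bounds the probability of the second case by $C\ep\,\E[w_S(h)(1+|(h,f_S)_\nabla|)]$. After each $\tau_l$ counted by $w_S$, the path hits $K$ within distance $20R$ of $S$ before $\tau_{l+1}$ with probability at least $c_\zeta$. By~\eqref{eqn-score}, the second case therefore contributes at most $C_\zeta\ep\sqrt M\leq\zeta\ep M$ to $\mathsf p$. It remains to bound $\mathsf p$ from below.

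\emph{Step 2: one increment.} Up to a factor $1+o_\ep(1)$, we may compute the probability of $(F_i\setminus F_{i-1})\cap\mathcal C_S$ as if $h^i$ were a GFF. Condition on the local set $K'=K(h^{i-1})$, and assume $K'\subset B_6$. Let $\sigma$ be the first time $W$ is within distance $R_0$ of $K'$, and $z_0=W_\sigma$. Define $\se$ and $\Psi_i$ as in Lemma~\ref{lem-entropy}, for $K'$ and $R_1=\zeta R$, and put $z=W_\se$. Condition also on $W$ before $\sigma$ and after $\se$. We keep only data for which
\begin{enumerate}[(a)]
\item $B_{2\zeta R}(z_0)\subset S^-$;
\item $G'(z_0,z)\geq g_0$ and $W[\se,\se+\delta^2]\subset B_{r/2}(z)$, where $G'$ is the Green's function off $K'$ and $g_0=g_0(M)$ is small;
\item the conditional means of the variables defining $\Xi_S$ have absolute value at most $\frac12\ep^{-3/4}$;
\item $F_{i-1}$ does not occur.
\end{enumerate}
By (c), $\mathcal C_S$ fails with conditional probability $O(\ep^2)$. By (a), (b) and (d), $F_i\setminus F_{i-1}$ occurs as soon as $\sT(h^i)\leq\se$. Between $\sigma$ and $\se$ the path is a Brownian path from $z_0$ to $z$ off $K'$. With $G''$ the Green's function off $K(h^i)$, the conditional probability that $\sT(h^i)>\se$ is therefore
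\[
\E\big[1\{\sT(h^i)>\sigma\}\,G''(z_0,z)/G'(z_0,z)\big].
\]

Apply Lemma~\ref{lem-mart} to the field $h^i$ and the sets $K(h^{i-1}-t\ep f_i)$, $t\in[0,1]$, which are continuous by I and III. The conditional mean of $h^i$ off $K'$ is that of $h^{i-1}$ minus $\ep u_i$. Suppose that $\sT(h^i)>\sigma$, that $G''\geq\ep^2G'$, and that $k$ is rough for neither $h^{i-1}$ nor $h^i$. Then $z$ is at bounded hyperbolic distance from $z_0$ in both domains, and $\dist(z_0,K(h^i))\geq R/\mathcal R$ by Beurling, if $\mathcal R=\mathcal R(M,\ep)$ is large. Hence $|\mathsf M_1-\mathsf M_0-\ep\Psi_i(z)|\leq\ep^2$. Choosing the sign in Lemma~\ref{lem-mart} to be that of $\Psi_i(z)$, we find that the conditional probability of $\sT(h^i)\leq\se$ is at least
\begin{equation}\label{eqn-increment}
\ep|\Psi_i(z)|-C_M\ep^2,
\end{equation}
minus the probability of roughness witnessed at $z_0$. After summing over $S$ and averaging, this last term tends to zero as $\xi\to\infty$. This follows from Lemma~\ref{lem-total} and Cauchy--Schwarz, since the number of squares which $W$ visits within distance $R$ of $K$ before $T$ has bounded second moment.

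\emph{Step 3: summation.} By (c), we may average~\eqref{eqn-increment} as if $h^{i-1}$ were a GFF. After this change the law of $(K',W)$ does not depend on $i$. Lemma~\ref{lem-entropy} then gives, conditionally on $K'$ and $z_0$,
\[
\sum_i\E|\Psi_i(z)|\geq\tfrac2\pi(1-3\zeta)M-C .
\]
With probability $1-C\zeta$, (a) holds for the square $S=S_k$. The sum $\sum_i|\Psi_i(z)|$ has $L^2$ norm at most $Ce^{2M}$. Condition (b) fails with probability at most $e^{-10M}$ if $g_0$ is small, because $r/\delta=e^{\zeta M}$. Condition (c) fails with probability $o_\ep(1)$ by~\eqref{eqn-score}. On (b) we have $|\Psi_i(z)|\leq C_M$, so imposing (d) costs at most $C_M\mathsf p$. Thus
\[
\mathsf p\geq\ep M\big(\tfrac2\pi\Eb[\chi_{S_k};\cA]-C\zeta\big)-C_M\ep\,\mathsf p .\qedhere
\]
\end{proof}

\subsection{Ties}\label{sec-ties}

Let $\varphi(y)=-\log(1-e^{-y})$. This is a decreasing involution of $(0,\infty)$, with $\Pi(y,\infty)=\frac2\pi\varphi(y)$ and $\int_0^\infty\varphi=\pi^2/6$. Let
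\[
\theta_k:=\inf\{\theta\geq0:\sT(h+\theta f_{S_k})>t_k\}.
\]
Let $\widehat B_k$ be the ball of radius $e^{\zeta M/2}R_k$ concentric with $S_k$, and let $t_k'=t_k+e^{\zeta M/2}R_k^2$. Let $\mathcal N_k$ be the event that $t_k'<t_{k-1}$, that $W[t_k,t'_k]\subset\widehat B_k$, and that $W[t'_k,t_{k-1}]$ disconnects $\widehat B_k$ from $\ol B_1$. Since $\delta_{k-1}=e^{\zeta M}R_k$, this event has probability $1-o_M(1)$ given $h$, the level-$k$ grids and $W[0,t_k]$. Put
\[
Y_k:=1_{\mathcal N_k}\min\{M,\varphi(\xi\theta_k)\}.
\]
Let $b_k$ be the length of $P$ after it first hits $W[0,t_k]$. It is non-increasing in $k$.

\begin{lem}\label{lem-jump}
On $\cA$, we have $\log(b_{k-1}/b_k)\geq Y_k$.
\end{lem}

\begin{proof}
Stop $P$ when it first hits $W[0,t_k]$, and let $l$ be the length of the stopped path inside $9S_k$. For $\theta>\theta_k$, its $D_{h+\theta f_{S_k}}$-length exceeds $s$, so $(e^{\xi\theta}-1)l>b_k$. On $\mathcal N_k$, the path hits $W[0,t_{k-1}]$ before it enters $9S_k$. Hence $b_{k-1}\geq b_k+l\geq b_k/(1-e^{-\xi\theta_k})$.
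\end{proof}

\begin{lem}\label{lem-rate}
Fix $\zeta$, and take $M$ and then $\xi$ large. For $y\in[\varphi(M),M]$ and all $[0,1]$-valued functions $g_k$ of $(Y_{k'})_{k'<k}$,
\[
\Eb[g_k1\{Y_k\geq y\};\cA]\geq\beta M\varphi(y)\Big(\frac2\pi\Eb[g_k;\cA]-C\zeta\Big).
\]
\end{lem}

\begin{proof}
Suppose that $W[T,t_k]\subset S$ and that $\mathcal N_k$ occurs. For $k'<k$, a ball contained in $K$ meets $W[0,t_{k'}]$ if and only if it meets $W[t'_k,t_{k'}]$, and then it does so along a path avoiding $9S$. So $g_k$ is determined by such paths, the grids, and $W$ after $t_k'$.

Given $W[0,t_k]$, the law of this future path is within $o_M(1)$ in total variation of the law obtained by moving $W_{t_k}$ to the center of $S$. Average $g_k$ over that law and over the coarser time grids, on the disconnection event. Subtract $\zeta$ and take the positive part. This gives an admissible weight $\chi_S$ which, on $\{W[T,t_k]\subset S\}$, bounds the conditional mean of $g_k1_{\mathcal N_k}$ from below. It satisfies $\Eb[\chi_{S_k};\cA]\geq\Eb[g_k;\cA]-C\zeta$.

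Put $\theta=\beta\varphi(y)$. On $E_S$ we have $\theta_k\leq\ep$. If also $\theta_k\in(l\theta,(l+1)\theta]$, then for the field $h+l\theta f_S$ the hitting time lies in the same block, $W[T,t_k]\subset S$ still holds, and $\theta_k\leq\theta$. The weight $\chi_S$ is unchanged. Applying Cameron--Martin for each $l\leq\ep/\theta$ gives
\[
\E[\chi_S;E_S]\leq(1+o_\ep(1))(\ep/\theta+1)\,\E\big[\chi_S;\ \sT(h)>0,\ W[T,t_k]\subset S,\ \theta_k\leq\theta\big].
\]
On $\mathcal N_k\cap\{\theta_k\leq\theta\}$ we have $Y_k\geq y$. Now use Lemma~\ref{lem-shift}.
\end{proof}

\subsection{Identification of the limit}\label{sec-conclude}

\begin{proof}[Proof of Theorems~\ref{thm-main} and~\ref{thm-Q}]
Work under $\PP[\,\cdot\mid\cA]$, and let $\pi_k(y)$ be the conditional probability that $Y_k\geq y$ given $(Y_{k'})_{k'<k}$. In Lemma~\ref{lem-rate}, take $g_k$ to be the indicator that $\pi_k(y)<\beta M\Pi(y,\infty)$, and integrate over $y$. This gives
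\begin{equation}\label{eqn-lower}
\Eb\int_0^\infty\big(\beta M\Pi(y,\infty)-\pi_k(y)\big)_+\,dy\leq C\zeta\beta M .
\end{equation}
In particular $\E\sum_kY_k\geq(\pi/3-C\zeta)\beta n$.

For the last level $k$, the path $W[T,t_k]$ surrounds $B_{r_*}(x)$ except with probability $e^{-cn}$, and then $b_k\geq\cL(r_*)$. Let $Y'_k=\log(b_{k-1}/b_k)-Y_k$, which is non-negative by Lemma~\ref{lem-jump}. Since $\sum_kY_k\leq n$, the bound~\eqref{eqn-total} gives
\begin{equation}\label{eqn-upper}
\E\sum_kY_k+\E\min\Big\{\sum_kY_k',\,n\Big\}\leq(1+2\zeta)\xi Qn+o(\beta n).
\end{equation}
Thus $\liminf\xi^2Q\geq\pi/3$, which with Proposition~\ref{prop-upper} proves Theorem~\ref{thm-Q}. The right side of~\eqref{eqn-upper} is therefore at most $(\pi/3+C\zeta)\beta n$. Let $\zeta\to0$ and $M\to\infty$ sufficiently slowly as $\xi\to\infty$. Comparing~\eqref{eqn-lower} with~\eqref{eqn-upper}, we get
\begin{equation}\label{eqn-rigid}
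\Eb\int_0^\infty\big|\pi_k(y)-\beta M\Pi(y,\infty)\big|\,dy=o(\beta M),\qquad\sum_kY'_k=o(\beta n)\ \text{ in probability}.
\end{equation}

Let $V$ be independent and uniform on $[0,n]$, and sum over the levels with $V\leq kM\leq V+\xi t$. By~\eqref{eqn-rigid}, $\sum\pi_k$ converges in probability to $t\,\Pi(\cdot,\infty)$ in $L^1(0,\infty)$, and $\sum Y'_k\to0$. The limit theorem for adapted arrays with deterministic limiting compensator~\cite{DR} shows that $\sum Y_k$, as a process in $t$, converges to $X$. The $L^1$ convergence rules out a drift from small jumps.

With probability $1-o_M(1)$, the path $W[T,t_k]$ stays in $B_{R_k}(x)$ and surrounds $B_{R_{k+1}}(x)$, so that $\cL(R_{k+1})\leq b_k\leq\cL(R_k)$. Since $X$ has no fixed discontinuities, $X^V\to X$ in finite-dimensional distributions.

The same argument applies jointly to two independent copies of $V$, whose ranges of levels are disjoint with high probability, and gives two independent copies of $X$. So the first two moments of the average in Theorem~\ref{thm-main} converge to $\E F$ and $(\E F)^2$.
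\end{proof}

\section{Proof of the upper bound}\label{sec-upper}

\subsection{Outline of the proof}

We construct short paths by exploring the negative set of a metric graph GFF. The harmonic average of the negative part of the boundary values will be called the \emph{mass}. As the exploration proceeds, mass either is carried to a larger scale or remains behind an expensive bottleneck. Suppose that the density of mass remaining at cost $u$ is $y(u)$. One unit of mass carried across one logarithmic scale replaces harmonic measure $2/\pi$ by new boundary. If this happens at cost $u$, the new boundary has only $A-u$ left to spend out of a total of $A$. So $y(A)$ increases per scale by
\[
\frac2\pi\,\mathcal I(A),\qquad\mathcal I(A):=\int_0^A\big(y(A-u)-y(A)\big)\,|dy(u)| .
\]
We choose $y$ so that this increase is absorbed by multiplying the cost by about $e^{\pi\beta/3}$, and carry out the resulting induction in blocks of $m$ scales.

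Fix a small $\ep>0$ and then a large $\xi$. Constants may depend on $\ep$. Put
\[
L=\log\xi,\quad\alpha=1/L,\quad b=(1+\ep)\beta,\quad q=(\pi/3+10\ep)\beta,\quad m=\beta^{-0.9},\quad\eta=\beta^{0.2},\quad\ell=\beta L^3,
\]
and
\[
y(u):=\frac b\alpha\log(1+u^{-\alpha}),\qquad\text{so that}\qquad|uy'(u)|=\frac b{1+u^\alpha}.
\]
We will show that $\xi Q<q$. The function $y$ is convex in $\log u$, and $y(u/X)\leq X^\alpha y(u)$ for $X\geq1$. In particular, dividing $u$ by a power of $\xi$ changes $y$ by a bounded factor. Put $u_0=\ep^L$. Then $|uy'|\geq\beta$ for $u\leq u_0$, and $|uy'|\geq c\alpha y$ for $u\geq u_0$. Since $(1+u^\alpha)(1+v^\alpha)\geq1+(u+v)^\alpha$,
\begin{equation}\label{eqn-area}
\mathcal I(A)=\iint_{u,v<A<u+v}|dy(u)|\,|dy(v)|\leq\frac{b^2}{1+A^\alpha}\iint_{u,v<1<u+v}\frac{du\,dv}{uv}=\frac{\pi^2}6\,b\,|Ay'(A)|.
\end{equation}

\subsection{Explorations}

In this section $h$ is a GFF on the metric graph of a fine square lattice in $U=(-1,1)^2$, with each edge of resistance $2\pi$. We use its strong Markov property freely~\cite{Lupu,LW}. Explored sets are connected, contain $\partial U$, and otherwise lie in a small fixed ball $B_*$ centered at $-i$. Let $d_1$ be the harmonic measure of $B_*$ from $0$; we take it small depending on $\ep$.

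The \emph{tips} are the boundary points of the unexplored component of $0$. They are cyclically ordered. Let $\omega$ be harmonic measure from $0$. We measure lengths of arcs of tips, and distances $d(x,x')$ between tips, by $\omega$. By~\cite[Theorem 1.1]{KL}, the effective conductance between two tips is
\begin{equation}\label{eqn-KL}
C(x,x')=(1+o(1))\frac{\omega(x)\,\omega(x')}{2\sin^2(\pi d(x,x'))}
\end{equation}
as the mesh tends to zero, uniformly over explored sets and for $d(x,x')$ bounded below. Discrete harmonic measures and Poisson kernels also converge uniformly to their continuum counterparts~\cite{CS}. These references treat boundary edges of full length. Near the boundary the proofs use only the maximum principle and Beurling-type estimates, which persist when boundary edges are shortened.

The \emph{lag} of a tip $x$ is $h_-(x)=\max\{-h(x),0\}$. A \emph{job} consists of an explored set, an arc $I$ of length $\Lambda$, and boundary values which are non-negative outside $I$. Its \emph{mass} is $\fm=\sum_x\omega(x)h_-(x)$. An \emph{exploration} of the job advances tips of $I$ and their descendants continuously, in an adapted way, through $\{h\leq-\ep_0\}$. By planarity the descendants form an arc $I_t$. Write its length as $\Lambda+\Delta_t$. For a tip $x\notin I$, let $\psi_t(x)=\omega_t(x)/\omega_0(x)$. Then $\Delta_t=\sum_{x\notin I}\omega_0(x)(1-\psi_t(x))$. Advancing a tip $u$ by resistance $dR$ gives
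\[
d\omega(x)=-\omega(u)\,C(u,x)\,dR,\qquad d\tau:=d\langle\fm\rangle=\omega(u)^2\,dR .
\]
The mass is a supermartingale, and it is a martingale if no boundary value is positive.

An exploration \emph{with threshold $\mu$} is stopped, and said to \emph{succeed}, if the mass reaches $\mu$ or the explored set reaches $\partial B_*$. It may also stop earlier. Its \emph{residual} is the expected final mass on the event that it does not succeed. Thresholds lie in $[\lambda_0,\lambda_1]$, where $\lambda_1\ll d_1$ is fixed and $\lambda_0$ will eventually tend to zero.

To \emph{set aside} part of the lag means to add its harmonic extension to the field. This raises the field, and the mass set aside, being the value of the extension at $0$, never changes. When later growth reduces the harmonic measure of the tips which carried it, the mass they lose is \emph{spread} onto the new tips.

All estimates below hold up to additive errors which vanish as the mesh and then $\ep_0$ tend to zero. These errors are uniform over jobs, thresholds, and costs in compact sets, and we omit them.

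\begin{lem}\label{lem-screen}
Consider an exploration with initial mass $\fm$ and threshold $\mu\geq\fm$, and a tip $x$ at distance $d$ from $I$.
\begin{enumerate}[(a)]
\item If $d\leq4d_1$, then $\E[1-\psi(x)]\leq\frac{1+\ep}\pi\sum_{u\in I}\omega(u)h_-(u)/d(u,x)$.
\item Both $\E[1-\psi(x)]$ and the probability that $d(x,I_t)$ falls to $d/2$ are at most $C\frac\fm d\min\{1,\mu/d\}$.
\item $\E\Delta\leq(\frac2\pi+\frac23\ep)\,\fm\log(\mu/\fm)+C\fm$, and $\PP[\Delta>v]\leq C\fm\mu/v^2$ for $v\geq\mu$.
\item On each side of $I$, within distance $d_1$, the function $\psi$ increases with the distance from $I$.
\end{enumerate}
\end{lem}

\begin{proof}
Enlarge $I$ by length $\ep_0$. Lower the field by a harmonic function so that it vanishes on the tips outside $I$ and equals $-h_--\ep_0$ on $I$. The lag is then at least $\ep_0$ on $I_t$ at all times. Let $J$ be the arc from $x$ to the point $i\in\partial U$ which avoids $I$. The flux
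\[
\Phi_t:=2\pi\sum_{u\in I_t}h_-(u)\,C(u,J)
\]
is a non-negative martingale. By~\eqref{eqn-KL}, as long as $d(x,I_t)$ exceeds a fixed $d_0>0$,
\begin{equation}\label{eqn-loss}
2\pi C(u,J)=(1+O(d_1))\frac{\omega(u)}{\pi d(u,x)},\qquad-d\log\psi(x)=\frac{d\tau}{2\sin^2(\pi d(u,x))}=\frac{1+O(d_1)}2\,d\langle\Phi\rangle .
\end{equation}
If $d(x,I_t)$ reaches $d_0$, then $\Phi_t\geq c\ep_0\log(\ep_0/d_0)$. The probability of this tends to zero with $d_0$. Until then, $\psi(x)e^{-(1+\ep/2)\Phi}$ is a bounded submartingale. This proves (a), and (d) follows from~\eqref{eqn-loss}.

By (a), the tips at distances in $[d/8,d]$ lose expected measure at most $C\fm$. So $d(x,I_t)$ falls by a quarter with probability at most $C\fm/d$. Applying this again at that moment gives the probability bound in (b). Before the distance halves we have $1-\psi(x)\leq C\tau/d^2$, and $\E\tau\leq2\fm\mu$ by It\^o's formula for $\fm_t(2\mu-\fm_t)$. For $d>4d_1$ the distance cannot halve. This proves (b). Integrating (a) and (b) over $x$, and using Markov's inequality for the tips beyond distance $v/4$, gives (c).
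\end{proof}

For a threshold $\lambda$ put $N=\max\{1,\Lambda/\lambda\}$, and define $N_t$ similarly from $I_t$. By (c), there is a universal $C_1$ such that
\begin{equation}\label{eqn-N}
\E N_t^{3/2}\leq N^{3/2}\big(1+C_1\sqrt{\fm/\lambda}\big),\qquad\E(N_t/N)^{1.8}\leq C .
\end{equation}

Let $\phi$ map the disc onto the unexplored domain, fixing $0$. Let $z$ be the point at distance $N\lambda$ from the circle above the midpoint of $I$. The \emph{Euclidean size} of $I$ is $\cD(I,\lambda):=(1-|z|)|\phi'(z)|$. By Koebe's theorem, it changes by a factor at most $Ce^{Ct}$ when $z$ moves hyperbolic distance $t$, and it is at least $c\lambda^2$.

\begin{lem}\label{lem-size}
\begin{enumerate}[(a)]
\item During an exploration from $I$, we have $\cD(I_t,\lambda)\leq C(N_t/N)^C\,\cD(I,\lambda)$.
\item If an arc of old tips has current length $\lambda'$ and had length at most $2\lambda'$ initially, then its size at scale $\lambda'$ has increased by at most a bounded factor.
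\item Let $\Lambda\geq\lambda$ and $\lambda'=e^{-m}\lambda$. For all but a proportion $C/m$ of the points $x\in I$, we have $\cD(\{x\},\lambda')\leq e^{-(1-\ep/2)m}N^C\,\cD(I,\lambda)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), let $w$ be the point of $U$ defining the current size. Green's functions decrease, so in the initial uniformization $w$ has height at least $cN_t\lambda$. From $w$, Brownian motion hits the union of the newly explored set and the $\lambda$-neighborhood of $I$ with probability at least $c$. This union is connected and has diameter at most $CN_t\lambda$ in the initial uniformization. So $w$ is within hyperbolic distance $C\log(2N_t/N)$ of the initial point. Conformal radii decrease, and (a) follows. The proof of (b) is the same. For (c), $\log\phi'$ is a Bloch function, so its increments over $m$ scales have mean square $O(m)$ on an arc of length $\lambda$~\cite{Makarov}. Apply Chebyshev's inequality.
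\end{proof}

\subsection{The induction hypothesis}

Put $c_*=10\log(1/\lambda_0)$. A \emph{piece} is a path, together with a level $l\leq0$ and a ball $B$ of radius $\varrho\geq\lambda_0^3$, such that $h\leq l$ on the path and $h\leq l-c_*$ on its part outside $B$. Its \emph{cost} is $\varrho^qe^{\xi l}$. An exploration has cost at most $u$ if each explored point is joined to the initial arc by pieces of total cost at most $u$. Cost bounds remain valid when the field is lowered. Lowering it by a constant $v$ multiplies them by $e^{-\xi v}$. Define
\[
\cT(I,\lambda):=(\lambda_0/\lambda^2)^{\ep\beta}\,\cD(I,\lambda)^q .
\]

\begin{prop}\label{prop-H}
For small enough $\lambda_0$, the following statement $\mathrm H(\lambda)$ holds for all $\lambda\in[\lambda_0,\lambda_1]$. For each job and each $u>0$, there is an exploration with threshold $\lambda$, cost at most $u\cT(I,\lambda)$, and residual at most
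\[
y(u)\,\lambda N^{3/2}\big(1+C_1\sqrt{\fm/\lambda}\big).
\]
\end{prop}

It suffices to treat $u\geq u_0$. Indeed, for $u<u_0$ apply the statement at $u_0$ to the field $h+v$, with $v=\beta\log(u_0/u)$. The cost is as required. The mass for $h$ exceeds that for $h+v$ by at most $v\lambda N_t$. Now use~\eqref{eqn-N} and $y(u_0)+v\leq y(u)$.

\begin{proof}[Proof of $\mathrm H(\lambda)$ for $\lambda\leq e^m\lambda_0$]
Let $B$ be the ball centered at the point defining $\cD=\cD(I,\lambda)$, with radius $X\cD=(u\cT(I,\lambda))^{1/q}$. Explore everything reachable through $B\cup\{h\leq-c_*\}$. Each explored point is reached by one piece. If there is no success, the remaining lag is at most $c_*$ and is carried by $I_t\setminus B$. By Beurling and the proof of Lemma~\ref{lem-size}(a),
\[
\omega(I_t\setminus B)\leq C\lambda N_t\min\{1,(N_t/N)^CX^{-1/2}\}\leq C\lambda N_t^{3/2}X^{-c}.
\]
We have $X\geq(u\lambda_0^{-\ep\beta}/2)^{1/q}$ and $c/q>\alpha$. So $Cc_*X^{-c}\leq y(u)$ for all $u\geq u_0$ if $\lambda_0$ is small.
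\end{proof}

From now on let $\lambda'=e^{-m}\lambda$, and assume $\mathrm H(\mu)$ for all $\mu\in[\lambda',\lambda/2]$. We first obtain a rough estimate at threshold $\lambda$.

\begin{lem}\label{lem-crude}
Let $\Lambda\geq\lambda'$ and $\cT^*\geq\sup_{\mu\in[\lambda',\lambda]}\cT(I,\mu)$. There is an exploration with threshold $\lambda$ and cost at most $u\cT^*$ whose residual is at most
\[
y(u)\big((1+\eta)\Lambda+Cm\fm\big)\quad\text{if }\Lambda\leq\lambda/2,\qquad Cy(u)\,\lambda N^{3/2}\quad\text{otherwise}.
\]
\end{lem}

\begin{proof}
We first prove the second bound for any $\Lambda$. Repeat the following round. Take a multiple of the current lag with mass $\lambda/4$, or all of it if there is less, and temporarily set aside the rest. Apply $\mathrm H(\lambda/2)$, with cost $u\cT^*/(2j^2)$ in round $j$. If this fails, permanently set aside what remains of that portion. Each round fails with probability at least $1/2$. Four consecutive failures leave no mass, so the number of rounds has an exponential tail. The residual of round $j$ is at most $Cj\,y(u)\,\lambda N_t^{3/2}(N_t/N)^{0.1}$, by Lemma~\ref{lem-size}(a). Sum using~\eqref{eqn-N} and H\"older's inequality.

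Now let $\Lambda\leq\lambda/2$. Apply $\mathrm H(\Lambda)$ with cost $(1-\eta)u\cT^*$. The residual is at most $y(u)((1+\eta)\Lambda+C\fm/\eta)$, and $1/\eta\leq m$. As long as we succeed, apply $\mathrm H(\mu_j)$ for $\mu_j=\min\{2^j\Lambda,\lambda/2\}$, and finish with the procedure above. There are at most $2m$ such rounds, and we give each the cost $\eta u\cT^*/(2m)$. Round $j$ takes place with probability at most $2\fm/\mu_j$. By Lemma~\ref{lem-screen}(c), it contributes at most $Cy(u)\fm$.
\end{proof}

\subsection{One block of scales}

The next lemma is where the sharp constant enters. Put
\[
\ol\cT:=e^{-(\pi/3+6\ep)\beta m}N^{C\beta}\,\cT(I,\lambda),
\]
with $C$ large enough to absorb the powers of $N$ in Lemma~\ref{lem-size}.

\begin{lem}\label{lem-sweep}
Suppose that $\Lambda\geq\lambda$ and that all lags are at most $\ell$. For each $A>0$ there is an exploration with threshold $\lambda$, cost at most $(1+2\eta)A\ol\cT$, and residual at most
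\[
(1+\beta^{0.12})\,\Lambda\,y\big(Ae^{-(\pi/3+5\ep)\beta m}\big)+\beta^{0.12}\,\fm .
\]
\end{lem}

\begin{proof}
We measure costs in units of $\ol\cT$ and put $y_*=y(A)$. We may assume $y_*\leq\ell$, since otherwise no exploration is needed. Note that $m\ell=\beta^{0.1}L^3$. We abandon the exploration if the whole arc becomes longer than $e^m\Lambda$. By Lemma~\ref{lem-screen}(c), this adds at most $Ce^{-m}\fm$ to the residual. Until then, Lemma~\ref{lem-size}(a) and Koebe's theorem show that $\cT(I',\mu)\leq e^{C\beta m}\ol\cT$ for every sub-arc $I'$ and every $\mu\in[\lambda',\lambda]$.

\emph{Step 1: the exploration.} We pass through $I$ from left to right, calling the tips not yet reached \emph{pending}. The $j$th \emph{turn} is as follows.
\begin{enumerate}[(1)]
\item Skip pending tips of total length $\beta y_*\lambda'$ and set aside their lag. The next arc of length $\lambda'$ is the \emph{cell}; the last cell is completed with tips outside $I$. Let $\fm_j\leq\ell\lambda'$ be its mass. Temporarily set aside all other lag.
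\item \emph{Run.} For $i=1,\dots,1/\eta$, carry out the exploration given by $\mathrm H(\lambda')$ with cost $u_i=i\eta A$. Each is started from the cell as it was at the beginning of the turn, and passes freely through what is already explored. Stop if the mass reaches $\eta\lambda'$, and call this a \emph{release at stage $i$}. If there is no release, set aside the remaining lag and end the turn.
\item \emph{Flush.} Apply Lemma~\ref{lem-crude} to the field raised by $2\ell$, with cost $\eta A$. Set aside the lag in excess of $2\ell$. Let $\Lambda^*$ be the length of the resulting arc.
\item \emph{Refill.} Add to the job the lag spread onto this arc during the turn by the pending tips, and by certain earlier cells specified in Step 4. Apply Lemma~\ref{lem-crude} with cost $A-u_{i-1}$, where here $u_0=0$. Set aside the remaining lag.
\end{enumerate}
We stop on success at threshold $\lambda$. Every path has cost at most $(1+2\eta)A$, and $\sum_j\fm_j\leq\fm$. The mass at the start of the refill will be at most $C\ell\Lambda^*$.

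\emph{Step 2: one run.} Condition on the beginning of the turn. Let $X_j=\max\{1,\cT(\text{cell},\lambda')/\ol\cT\}\leq e^{C\beta m}$. Further exploration decreases the expectation of the concave increasing function $\min\{\fm,\eta\lambda'\}$. Comparing with the $i$th exploration alone, the expected mass after stage $i$, on the event of no release so far, is at most
\[
\bar y_i:=(1+\eta)\,\lambda'\,y(u_i/X_j)+\eta\,\fm_j .
\]
Write $\bar y=\bar y_{1/\eta}$, and let $\bar y-e_j$, with $e_j\geq0$, be the expected mass set aside at the end of a run without release. Let $q_i$ be the expected mass released at stage $i$. Then
\begin{equation}\label{eqn-release}
\sum_{i'>i}q_{i'}\leq\bar y_i-\bar y+e_j,\qquad\sum_iq_i\leq\fm_j .
\end{equation}
By Lemma~\ref{lem-screen}(c), the length of the arc at the moment of release has expectation at most $C\fm_j/\eta$ on that event. A flush after stage $i$ adds expected length at most $(\frac2\pi+\ep)mq_i$. In particular $\E\Lambda^*\leq Cm\fm_j$, where $\Lambda^*=0$ if there is no release.

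For bookkeeping, when there is no release we place a constant \emph{fictitious} lag on the arc, with expected mass $e_j$. The real and fictitious lag left by the run then have expected mass $\bar y\geq y_*\lambda'$. We \emph{mark} a fixed proportion of it, with expected mass exactly $y_*\lambda'$.

\emph{Step 3: losses.} By Lemma~\ref{lem-screen}(b), a turn removes from a tip at distance $d\geq\lambda'$ an expected proportion at most $C\ell\lambda'\min\{1/d,\lambda/d^2\}$ of its harmonic measure. The refill is included, since its expected mass is at most $C\ell m\fm_j\leq\fm_j$. For $d<\lambda'$, part (a) and the bound $\ell/\eta$ on the probability of release give $C\ell\log(e\lambda'/d)+\ell/\eta$. The distance from a tip left behind to the pending arc grows by at least $\lambda'$ in each turn. So a tip at distance $d$ from the next cell loses, over all later turns, an expected proportion at most
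\begin{equation}\label{eqn-future}
C\ell\big(m+\log_+(\lambda'/d)\big).
\end{equation}
In particular, at least half of the fictitious mass survives in expectation.

The total expected loss of the pending tips is at most $Cm\ell\Lambda$. By Lemma~\ref{lem-size}(b) and (c), it follows that $X_j=1$ for all but an expected proportion $O(m\ell+1/m)$ of the cells. For the others, $y(A/X_j)\leq y_*+C\beta m|Ay'(A)|$.

\emph{Step 4: the marked lag is evenly distributed.} Suppose $y_*\geq\beta^2$, and put $\eta_1=\beta^{0.04}$. Call turn $j$ \emph{regular} if, for every $k$ with $\beta^{-5}\leq k\leq\min\{j-1,e^m\}$, the arc formed by the preceding $k$ turns currently has length $(1\pm\eta_1)k\lambda'$ and carries marked mass $(1\pm\eta_1)ky_*\lambda'$ on the tips where it was placed.

The marked masses at the time of marking, minus $y_*\lambda'$, are martingale differences with variance at most $y_*\lambda'^2$. By Doob's inequality on dyadic ranges of $k$, their sums violate regularity with probability at most $\beta^2$. The excess lengths have mean at most $Cm\ell\lambda'$ per turn. The marked mass later lost has mean at most $Cm\ell y_*\lambda'$ per turn, by~\eqref{eqn-future} and the gap in (1). By the weak-type maximal inequality for averages of a sequence, the expected proportion of irregular turns is at most $Cm\ell/\eta_1\leq\eta_1$.

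In the refill of a regular turn, we add the lag spread by the real marked lag of turns $j-k$, for $k$ in the above range. In an irregular turn, or if $y_*<\beta^2$, we add none. By Lemma~\ref{lem-screen}(d) and summation by parts, in a regular turn the marked mass lost by these tips is $y_*$ times their lost length, up to $C\eta_1y_*\Lambda^*$. This also verifies the bound $C\ell\Lambda^*$ on the mass of the refill.

\emph{Step 5: accounting.} Let $\mathcal V$ be the sum of the mass permanently set aside, the surviving fictitious mass, and $y_*$ times the pending length. Initially $\mathcal V=y_*\Lambda$. By Step 3, the residual is at most $\E\mathcal V_{\rm final}-\frac12\E\sum_je_j$. We bound the expected increments of $\mathcal V$, summed over all turns.

\emph{Cells.} Each contributes $\bar y-y_*\lambda'$. By Step 3, these and the skipped lag total at most
\[
\Lambda\big(\ep\beta m|Ay'(A)|+C\eta y_*\big)+\eta\fm .
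\]

\emph{Pending lag spread by runs.} A pending tip at distance $d$ loses an expected proportion at most $C\min\{1,\fm_j/d,\fm_j\lambda'/d^2\}$. Tips with $d\leq\fm_j/\sqrt\ell$ or $d\geq\lambda'$ contribute at most $C\sqrt\ell\,\fm_j$. The others lose a proportion $C\sqrt\ell$, and each tip is in this range for at most two turns. The total is at most $C\sqrt\ell\,\fm$.

\emph{Releases.} In the flush, raising the field multiplies the available cost by $e^{2L^3}$. So the excess set aside totals at most $\beta\fm$. By Lemma~\ref{lem-crude}, the refill after a release at stage $i$ leaves expected mass $y(A-u_{i-1})\Lambda^*$, up to the following errors:
\begin{itemize}
\item relative errors $\eta+C\beta m$;
\item the term $Cy_*m\cdot\ell\Lambda^*$;
\item the pending lag spread by the refill, which is at most $C\ell m\cdot\ell\Lambda^*$;
\item the arcs with $\Lambda^*>\lambda/2$, which contribute $Cy_*\fm_j$ by Lemma~\ref{lem-screen}(c).
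\end{itemize}
Since $y(A-u_{i-1})\leq Cy_*\leq C\ell$, these total at most $\beta^{0.19}\fm$.

The length $\Lambda^*-\lambda'$ has been taken from other tips. Each unit taken from a pending tip lowers $\mathcal V$ by $y_*$. So does each unit taken from the tips used in Step 4, up to the error given there. We claim that crediting all of $\Lambda^*$ at rate $y_*$ makes a total error of at most $\beta^{0.13}y_*\Lambda+\beta\fm$. If $y_*<\beta^2$, the whole credit is at most $Cy_*m\fm\leq\beta\fm$. Otherwise, the uncredited length consists of the cell itself, the losses within the last $\beta^{-5}$ turns, the losses beyond distance $\lambda$ or outside $I$, and the losses in irregular turns. By Lemma~\ref{lem-screen}(b) and Step 4, its expected total is at most $C(1/\eta+L+\eta_1m)\ell\Lambda\leq\beta^{0.135}\Lambda$. This proves the claim.

What remains, apart from a term $Cy_*\fm_j/\eta$ from the length at release, is
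\[
\Big(\frac2\pi+\ep\Big)m\sum_iq_i\big(y(A-u_{i-1})-y(A)\big)
\]
for each turn. The last factor increases in $i$ and vanishes for $i=1$. Summing by parts with~\eqref{eqn-release} bounds the sum by
\[
\lambda'\,\mathcal I(A)+Cy_*\big(\beta m\,y_*\lambda'+\eta\fm_j+e_j\big).
\]
Since $Cmy_*\leq1/2$, the term involving $e_j$ is absorbed by the surviving fictitious mass. Altogether, the residual is at most
\[
\Lambda\Big(y_*+\big(\tfrac2\pi+\ep\big)m\,\mathcal I(A)+\ep\beta m|Ay'(A)|+\beta^{0.12}y_*\Big)+\beta^{0.12}\fm .
\]
Now use~\eqref{eqn-area} and the convexity bound $y(Ae^{-t})\geq y(A)+t|Ay'(A)|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-H}]
We deduce $\mathrm H(\lambda)$ for $u\geq u_0$. Enlarge the arc so that $\Lambda\geq\lambda$, and write $\cT=\cT(I,\lambda)$. Apply Lemma~\ref{lem-crude} with cost $\eta u\cT$. Apply it again, with the same cost, to the field raised by $\ell$, and set aside the lag in excess of $\ell$. Since $e^{\xi\ell}=e^{L^3}$, the expected mass set aside is at most $\beta y(u)\lambda N^{3/2}$. Since mass is a supermartingale, the expected mass which remains without success is at most $Cy(u)\lambda N^{3/2}$.

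Apply Lemma~\ref{lem-sweep} to the resulting job, with $A\ol\cT=(1-5\eta)u\cT$. The total cost is at most $u\cT$. By Lemma~\ref{lem-size}(a),
\[
Ae^{-(\pi/3+5\ep)\beta m}\geq ue^{\ep\beta m/2}N_t^{-C\beta}.
\]
So the residual is at most
\[
(1+\beta^{0.12})\,y(ue^{\ep\beta m/2})\,\lambda\,\E N_t^{3/2}+C\beta^{0.12}y(u)\,\lambda N^{3/2}.
\]
For $u\geq u_0$ we have $y(ue^{\ep\beta m/2})\leq(1-c\beta^{0.1}/L)\,y(u)$. This gain exceeds the errors when $\xi$ is large, and~\eqref{eqn-N} completes the induction.
\end{proof}

\subsection{Comparison with the LQG metric}

\begin{proof}[Proof of Proposition~\ref{prop-upper}]
Suppose that $\xi Q\geq q$. Here $\xi$ is fixed and constants may depend on it. Let $h$ have boundary value $-1$. Raise it to obtain a job with lag $1/2$ on an arc of length $\lambda_1$ around $-i$ and zero boundary values elsewhere. Apply $\mathrm H(\lambda_1)$ with $u$ so large that the residual is at most $\lambda_1/8$.

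The mass is a martingale, and $\partial B_*$ is reached with probability $O(\lambda_1/d_1)$. So the mass reaches $\lambda_1$ with probability at least $1/4$. Its quadratic variation $\tau$ is the decrease of the Green's function at $0$. Hence there is $c_0>0$, independent of $\lambda_0$, such that with probability at least $1/8$ some path of cost at most $C\lambda_0^{\ep\beta}$ joins $\partial U$ to a point at distance $2c_0$ from it.

Put $n_0=\log(1/\lambda_0)$. Consider dyadic $r\in[\lambda_0^3,c_0/100]$ and $z\in\frac r{100}\mathbb Z^2$ at distance at least $c_0/2$ from $\partial U$. By~\cite[Proposition 2.1]{DGS}, a zero-boundary discrete GFF in a box has a circuit around a concentric annulus on which it is at least $-v$, with probability at least $1-e^{-cv^2}$. Combine this with the Markov property, Gaussian bounds for the harmonic part, and a union bound. With probability tending to one as $\lambda_0\to0$, for all these $(z,r)$:
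\begin{itemize}
\item $|h_r(z)|\leq8n_0$;
\item every path from $B_{r/10}(z)$ to $\partial B_r(z)$ contains a point where $h\geq h_r(z)-n_0^{2/3}$.
\end{itemize}

On this event, look at the part of our path which crosses from distance $c_0$ to distance $2c_0$. A subpath with $h\leq-c_*$ has diameter $O(\lambda_0^3)$, so each piece has diameter $O(\varrho)$. Each piece of diameter at least $10\lambda_0^3$ lies in a ball $B_{Cr}(z)$ with $r$ comparable to its diameter and $h_r(z)\leq l+n_0^{2/3}$. Group consecutive smaller pieces into subpaths with diameter of order $\lambda_0^3$, and charge each group to its piece of highest level. Incomplete groups are absorbed by a neighboring ball. We obtain a chain of overlapping balls $B_{Cr_i}(z_i)$ crossing the region between the two distances, with
\[
\sum_ir_i^{\,q}e^{\xi h_{r_i}(z_i)}\leq Ce^{\xi n_0^{2/3}}\lambda_0^{\ep\beta}\leq\lambda_0^{\ep\beta/2}.
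\]

This is a closed event for finitely many circle averages. Letting the mesh tend to zero, it holds with probability at least $1/10$ for the continuum GFF in $U$. Away from $\partial U$, that field is locally absolutely continuous with respect to the whole-plane GFF, modulo additive constant. By V, with high probability each $B_{Cr_i}(z_i)$ is surrounded by a loop of length at most $\lambda_0^{-\ep\beta/4}r_i^{\xi Q}e^{\xi h_{r_i}(z_i)}$. The displayed bound forces the radii to be small with high probability, and then the loops contain a path across a fixed annulus, as in~\cite[Lemma 3.4]{DG-compare}. Since $\xi Q\geq q$, this path has $D_h$-length at most $\lambda_0^{\ep\beta/4}$. Letting $\lambda_0\to0$ contradicts the positivity of the distance across the annulus.

Hence $\xi^2Q<\pi/3+10\ep$ for all large $\xi$.
\end{proof}

\end{document}
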